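\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\SU{\mathrm{SU}}
\newcommand\SO{\mathrm{SO}}
\newcommand\G{\Gamma}
\newcommand\g{\mathfrak{g}}
\newcommand\ii{\mathrm{i}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[]{Convex projective deformations of cusped hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume with $t\geq 1$ cusps. Its hyperbolic structure is also a properly convex projective structure. As such, it is known to deform when $M$ satisfies a cohomological condition or contains an embedded totally geodesic surface.

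Refining the count of equations by which Falbel and Guilloux bound the dimension of complex character varieties, we prove that it always deforms: it lies in a family of dimension at least $t$ of properly convex structures of finite volume. Likewise, $\pi_1(M)$ always has discrete, faithful and Zariski-dense deformations in $\SU(3,1)$. Moreover, either $M$ has a deformation in which all cusps remain hyperbolic, or the double of $M$ carries a properly convex structure.
\end{abstract}

\maketitle

\section*{Introduction}

Properly convex projective structures are a natural enlargement of complete hyperbolic structures: the Klein ball is replaced by any bounded convex open subset of an affine chart. Mostow--Prasad rigidity does not apply to them, and a basic problem is to decide which hyperbolic $3$-manifolds deform in this larger class. Among closed manifolds both behaviours occur, and the computations of Cooper--Long--Thistlethwaite \cite{CLTh} show that most small examples are rigid.

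For cusped manifolds, deformations were obtained by bending along totally geodesic surfaces \cite{Marquis,BM}, and by an explicit computation for the figure eight knot \cite{Bal15}. The general results assume that the manifold is infinitesimally projectively rigid relative to its boundary, a condition studied by Heusener--Porti \cite{HP}. It makes the holonomy a smooth point of the representation variety, so that one can argue by transversality. Under this hypothesis, Ballas--Danciger--Lee \cite{BDL} open the cusps into totally geodesic tori, and Ballas \cite{Bal21} constructs a family of structures with one parameter for each cusp. The cusps of the latter generically have infinite volume; he obtains cusps of finite volume in the presence of a suitable symmetry. The projective Dehn surgery announced in \cite{BDLM} also assumes infinitesimal rigidity. The hypothesis fails for infinitely many manifolds. To our knowledge, it was open whether an orientable cusped hyperbolic $3$-manifold can be rigid among convex projective manifolds.

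In this paper we show that none is rigid. A manifold with $t$ cusps has a family of convex deformations of dimension at least $t$, all of finite volume.

Our starting point is the lower bound of Falbel--Guilloux \cite{FG} for the dimension of character varieties, which extends that of Thurston \cite{Thurston} and Culler--Shalen \cite{CS} (see also \cite{Porti}). They drill an arc from each torus, which turns it into a surface of genus two, and count equations in the smooth representation variety of that surface. No smoothness is required for the $3$-manifold. For $\SL(4,\C)$ the bound is $3t$. However, it gives no real deformation outside $\SO(3,1)$, and no control of the peripheral eigenvalues, on which convexity depends. We run their count equivariantly for projective duality, with a prescribed family of cusps. The even equations determine the even unknowns. The odd unknowns outnumber the odd equations by $t$, and the Borsuk--Ulam theorem provides real solutions. The splitting of the Lie algebra under duality is standard \cite{HP,Bal21}, and this use of odd maps is classical in bifurcation theory \cite{Rabinowitz}.

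We first carry out the argument for deformations of finite volume (Theorem \ref{thm:finite}). We then vary the group and the family of cusps, and prove the main Theorem \ref{thm:general}. It gives discrete and faithful deformations in $\SU(3,1)$ for every orientable cusped manifold. For comparison, the figure eight knot group has deformations in $\SU(3,1)$ which preserve parabolics \cite{BPW}, whereas two Bianchi groups, which have torsion, have no discrete and faithful deformation there \cite{PT}. Theorem \ref{thm:general} also replaces the infinitesimal hypothesis of \cite{BDL} by the absence of actual deformations with hyperbolic cusps. We do not prove that the cusps can always be opened.

\section{A model case}\label{s:model}

Throughout, $M$ is a compact connected orientable $3$-manifold whose interior is complete hyperbolic of finite volume, with boundary tori $T_1,\dots,T_t$ and $t\geq1$. We write $\G=\pi_1(M)$ and fix peripheral subgroups $\Delta_i=\pi_1(T_i)\subset\G$. In this section $G=\SL(4,\R)$. The results that we quote are stated in section \ref{s:background}.

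Matrices are written in blocks of sizes $1,2,1$. Put
$$J=\begin{pmatrix}0&0&-1\\0&I&0\\-1&0&0\end{pmatrix},\qquad \theta(g)=J(g^{T})^{-1}J.$$
Let $H\simeq\SO_0(3,1)$ be the identity component of the fixed group of $\theta$, and let $\rho_0:\G\to H$ be the hyperbolic holonomy. For a vector space $E$ with an involution, $E^+$ and $E^-$ denote its even and odd parts. The Lie algebra $\g$ of $G$ is the sum of the irreducible real $H$-modules $\g^+=\mathfrak{so}(3,1)$ and $\g^-$, of dimensions $6$ and $9$.

For $\beta,u\in\R^2$, let
$$X_\beta(u)=\begin{pmatrix}0&u^T&0\\0&\langle\beta,u\rangle\beta\beta^T&u\\0&0&0\end{pmatrix}-\frac{|\beta|^2\langle\beta,u\rangle}{4}\,I .$$
For fixed $\beta$ these matrices commute, and $\theta X_\beta=X_{-\beta}$. Up to scalars and a rotation, they form the Lie algebras used in \cite{Bal15}. Identify $\R^2$ with $\C$. For $\mathrm{Im}\,\tau>0$, define a representation of $\Z^2$ by
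\begin{equation}\label{eq:phi}
\varphi_{\tau,\beta}(j,k)=\exp X_\beta(j+k\tau).
\end{equation}
The $\varphi_{\tau,0}$ are the holonomies of hyperbolic cusps. So we may choose bases of the $\Delta_i$, elements $g_i^0\in H$ and numbers $\tau_i^0$ such that $\rho_0|_{\Delta_i}=g_i^0\varphi_{\tau_i^0,0}(g_i^0)^{-1}$.

\begin{thm}\label{thm:finite}
There are a germ $(Z,0)$ of real analytic set with
$$\dim(Z)\geq t$$
and an analytic family $(\rho_z)_{z\in Z}$ of representations $\G\to\SL(4,\R)$ deforming $\rho_0$, which are the holonomies of pairwise inequivalent marked properly convex structures of finite volume on the interior of $M$. For $z\neq0$, the image of $\rho_z$ is Zariski-dense.
\end{thm}

By the curve selection lemma, the hyperbolic structure is in particular the endpoint of an arc of such structures.

Only two features of \eqref{eq:phi} enter the count:
\begin{itemize}
\item A \emph{cusp family} is an analytic map $(\tau,p)\mapsto\varphi_{\tau,p}\in\Hom(\Z^2,G)$, where $p$ ranges over a finite-dimensional real vector space $P$, such that $\varphi_{\tau,0}$ is as above and $\theta\circ\varphi_{\tau,p}=\varphi_{\tau,-p}$.
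\item A subset $Q=-Q$ of $P$ is \emph{separating} if, for $\tau,\tau'$ in any given compact set and $p,p'\in Q$ small enough, $\varphi_{\tau,p}$ and $\varphi_{\tau',p'}$ are conjugate only when $(\tau,p)=(\tau',p')$.
\end{itemize}
Here and below, conjugacy of representations is meant in $\GL(4,\C)$.

\begin{prop}\label{prop:reduction}
Given a cusp family, there are an integer $n$, a symmetric neighbourhood $U$ of $0$ in $\R^n\times P^t$, an odd analytic map
$$F:U\to\R^{n+t},$$
and a deformation $\rho_z:\G\to G$ of $\rho_0$ indexed by the zeros $z=(y,p_1,\dots,p_t)$ of $F$, with the following properties.
\begin{enumerate}
\item[(a)] We have $\rho_{-z}=\theta\circ\rho_z$ and $\rho_z|_{\Delta_i}=g_i(z)\varphi_{\tau_i(z),p_i}\,g_i(z)^{-1}$. The maps $g_i$, $\tau_i$ and $z\mapsto\rho_z(\gamma)$ extend analytically to $U$, with $g_i(0)=g_i^0$ and $\tau_i(0)=\tau_i^0$.
\item[(b)] If $Q$ is separating, the $\rho_z$ with $z$ small and all $p_i\in Q$ are pairwise non-conjugate. They are Zariski-dense in $G$ when $z\neq0$.
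\end{enumerate}
\end{prop}

\begin{proof}
We begin as in \cite{FG}, but treat all the tori at once.

\smallskip
\noindent{\bf Drilling.} Choose $\gamma_i\in\G\setminus\Delta_i$. Choose disjoint properly embedded arcs in $M$, the $i$-th one having both ends in a small disc of $T_i$ and representing $\gamma_i$. Their exterior $M'$ is bounded by $t$ surfaces of genus two, so $\chi(M')=-t$. As $M'$ has the homotopy type of a finite $2$-complex with one vertex,
$$\G'=\pi_1(M')=\langle x_1,\dots,x_m\mid w_1,\dots,w_l\rangle,\qquad m-1=l+t.$$
Standard generators of the $i$-th surface give elements $a_i,b_i,c_i,d_i$ of $\G'$ with $[a_i,b_i][c_i,d_i]=1$, where $d_i$ is a meridian of the arc. The group $\G$ is the quotient of $\G'$ by the normal closure of the $d_i$. In this quotient, $(a_i,b_i)$ becomes the chosen basis of $\Delta_i$ and $c_i$ becomes $\gamma_i$. We fix words in the $x_j$ representing these elements.

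Let $V=\{(A,B,C,D)\in G^4\mid [A,B][C,D]=1\}$ and
$$\sigma_i=(\rho_0(a_i),\rho_0(b_i),\rho_0(\gamma_i),1)\in V.$$

\begin{lem}\label{lem:surface}
The equation of $V$ is a submersion at $\sigma_i$. The tangent space $W_i$ of $V$ at $\sigma_i$ satisfies $\dim W_i^+=18$ and $\dim W_i^-=27$.
\end{lem}

\begin{proof}
The images of $\Delta_i$ and $\gamma_i\Delta_i\gamma_i^{-1}$ are lattices in two opposite unipotent subgroups, and these subgroups generate $H$. Hence the entries of $\sigma_i$ have no common non-zero fixed vector in $\g$. By Theorem \ref{thm:classical}(1), the differential $\g^4\to\g$ is onto. It commutes with $\theta$, so $\dim W_i^\pm=3\dim\g^\pm$.
\end{proof}

In the coordinates $v\mapsto\exp(v)\sigma_i$ on $G^4$, the involution $\theta$ is linear. Composing with an equivariant linear projection $\g^4\to W_i$, we get an equivariant analytic map $\pi_i$ from a neighbourhood of $\sigma_i$ in $G^4$ to $W_i$. It restricts to a chart of $V$.

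\smallskip
\noindent{\bf The equations.} Let $x^0\in H^m$ be the point given by $\rho_0$. The tangent space to its conjugacy class is a copy of $\g$ in $\g^m$; let $\mathfrak s$ be a $\theta$-invariant complement. The centralizer of $X_0(\R^2)$ in $\g$ is
$$\mathfrak z=X_0(\R^2)\oplus\R E_{14},$$
where the elementary matrix $E_{14}$ is odd. Let $\mathfrak n$ be a $\theta$-invariant complement of $\mathfrak z$ in $\g$.

Our unknowns are $\xi\in\mathfrak s$ and, for each $i$, elements $\eta_i\in\mathfrak n$, $\zeta_i\in\g$, $\tau_i-\tau_i^0\in\C$ and $p_i\in P$, all close to $0$. Put $x=\exp(\xi)x^0$, $g_i=g_i^0\exp(\eta_i)$ and
$$\psi_i=\big(g_i\varphi_{\tau_i,p_i}(1,0)g_i^{-1},\ g_i\varphi_{\tau_i,p_i}(0,1)g_i^{-1},\ \exp(\zeta_i)\rho_0(\gamma_i),\ 1\big)\in V.$$
Let $\Phi$ be the analytic map with values in $\g^l\oplus\bigoplus_iW_i$ whose components are
$$\log w_j(x)\qquad\text{and}\qquad \pi_i\big(a_i(x),b_i(x),c_i(x),d_i(x)\big)-\pi_i(\psi_i).$$
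At a zero of $\Phi$, the point $x$ is a representation of $\G'$. The quadruple $(a_i(x),\dots,d_i(x))$ then lies in $V$, and so equals $\psi_i$. Thus $x$ factors through $\G$, and its restriction to $\Delta_i$ is $g_i\varphi_{\tau_i,p_i}g_i^{-1}$.

The map $\Phi$ is equivariant if we declare $\tau_i$ even and $p_i$ odd. The dimensions are as follows, with unknowns on the left and equations on the right:
$$\begin{array}{l|ccccc|cc}
&\xi&(\eta_i)&(\zeta_i)&(\tau_i)&(p_i)&\g^l&\bigoplus W_i\\ \hline
\text{even}&6(l+t)&4t&6t&2t&0&6l&18t\\
\text{odd}&9(l+t)&8t&9t&0&t\dim P&9l&27t
\end{array}$$
There are as many even unknowns as even equations. With $n=9l+26t$, there are $n+t\dim P$ odd unknowns and $n+t$ odd equations.

\begin{lem}\label{lem:even}
The differential of $\Phi$ at $0$ is an isomorphism between the even parts.
\end{lem}

\begin{proof}
It suffices to prove injectivity. Let $(\dot\xi,\dot\eta_i,\dot\zeta_i,\dot\tau_i)$ be an even vector in the kernel. The first equations say that $\dot\xi$ is a cocycle of $\G'$ with values in $\g^+$. Its values on $a_i,b_i,c_i,d_i$ therefore form a vector of $W_i$, which equals $\dot\psi_i$ by the second equations. So $\dot\xi$ descends to $\G$, and on each $\Delta_i$ it is tangent to a path of parabolic representations. By Theorem \ref{thm:classical}(2) it is a coboundary. As $\dot\xi\in\mathfrak s$, it vanishes.

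Hence $\dot\psi_i=0$. The third entry gives $\dot\zeta_i=0$. The first says that $\dot\eta_i$ is fixed by $\exp X_0(1)$, whose centralizer in $\g^+\simeq\mathfrak{sl}(2,\C)$ is $\mathfrak z^+$. So $\dot\eta_i=0$, and the second entry gives $\dot\tau_i=0$.
\end{proof}

Write $z$ for the odd unknowns. By the implicit function theorem, the equation $\Phi^+=0$ determines the even unknowns as an analytic function $e(z)$. By uniqueness, $e(-z)=e(z)$. So $F(z)=\Phi^-(e(z),z)$ is odd, and (a) follows.

\smallskip
\noindent{\bf Conjugacy.} Suppose that $\rho_{z'_k}=h_k\rho_{z_k}h_k^{-1}$, where $z_k,z_k'\to0$ have their cusp parameters in $Q$. Every limit of $h_k/\|h_k\|$ commutes with the absolutely irreducible group $\rho_0(\G)$, and so is scalar. After rescaling, $h_k\to1$ in $\SL(4,\C)$. The map $(h,\xi)\mapsto h\exp(\xi)x^0h^{-1}$ on $\SL(4,\C)\times(\mathfrak s\otimes\C)$ is a local diffeomorphism at $(1,0)$. So, for large $k$, the points $z_k$ and $z'_k$ have the same $\xi$, hence the same $\psi_i$ and $\zeta_i$. They have the same $(\tau_i,p_i)$ since $Q$ is separating. They have the same $\eta_i$ since, by the choice of $\mathfrak n$, the map
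$$(\eta,\tau,p)\mapsto(e^{\eta}\varphi_{\tau,p}\,e^{-\eta},\tau,p)$$
is an immersion at $(0,\tau_i^0,0)$. Thus $z_k=z_k'$.

\smallskip
\noindent{\bf Density.} Suppose that $z_k\to0$ as above, and that the Zariski closure of $\rho_{z_k}(\G)$ has Lie algebra $\mathfrak l_k\neq\g$. For large $k$ the group is infinite, since it contains an element with an eigenvalue of modulus greater than $1$. So a subsequence of $\mathfrak l_k$ converges to a proper non-zero subalgebra. The limit is invariant under $\rho_0(\G)$, hence under $H$ by Borel density. As $\g^-$ is not a subalgebra, the limit is $\g^+$.

By Theorem \ref{thm:classical}(3), elements tending to $1$ conjugate $\rho_{z_k}$ into the normalizer of $\g^+$. The group $H$ is open in this normalizer, so for large $k$ they conjugate $\rho_{z_k}$ into $H$. Then $\rho_{z_k}$ is conjugate to $\theta\circ\rho_{z_k}=\rho_{-z_k}$, and $z_k=0$.
\end{proof}

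Over $\C$, the number of equations bounds the codimension of their zero set. Over $\R$, this remains true for odd equations. The sets below are bounded and subanalytic, and we use their dimension theory as in \cite{DM}. The empty set has dimension $-1$.

\begin{prop}\label{prop:BU}
Let $K$ be a compact, convex, symmetric and semialgebraic neighbourhood of $0$ in $\R^q$. Let $F$ be an odd analytic map from a neighbourhood of $K$ to $\R^{q-t}$. Let $\pi:\R^q\to\R^{q'}$ be a linear map which does not vanish on $S=F^{-1}(0)\cap\partial K$. Then $\dim\pi(S)\geq t-1$.
\end{prop}

\begin{proof}
Suppose $\dim\pi(S)\leq t-2$. The linear maps $\ell:\R^{q'}\to\R^{t-1}$ that kill a given non-zero vector have codimension $t-1$. So those that kill some vector of $\pi(S)$ have positive codimension, and some $\ell$ vanishes nowhere on $\pi(S)$. Then $(F,\ell\circ\pi):\partial K\to\R^{q-1}$ is odd and has no zero. This contradicts the Borsuk--Ulam theorem.
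\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Apply Proposition \ref{prop:reduction} to the family \eqref{eq:phi}. Here $P=\R^2$, and $P$ is separating by Lemma \ref{lem:cubic} below. The map $F$ has $n+2t$ variables and $n+t$ components. By Proposition \ref{prop:BU} with $\pi$ the identity, $Z=F^{-1}(0)$ meets every small sphere in dimension at least $t-1$. So $Z$ has dimension at least $t$ at $0$.

Each $\rho_z(\Delta_i)$ is triangularizable over $\R$, with at most two distinct weights. By Theorem \ref{thm:CLT}, $\rho_z$ is the holonomy of a properly convex structure with generalized cusps when $z$ is small. By Theorem \ref{thm:BCL}, these cusps have type $0$ or $1$ and the volume is finite.

Equivalent structures have holonomies which are conjugate up to a character $\G\to\{\pm1\}$. As $\G$ is torsion-free, the traces of $\rho_0$ are positive. So, for small $z$, are the traces of $\rho_z$ on a finite generating set, and the character is trivial. We conclude by Proposition \ref{prop:reduction}(b).
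\end{proof}

\section{Background on representation varieties and cusps}\label{s:background}

This section gathers the quoted results and describes a larger cusp family, which contains \eqref{eq:phi}.

\subsection{Smoothness and rigidity}

\begin{thm}\label{thm:classical}
Let $G$ be a semisimple Lie group with Lie algebra $\g$.
\begin{enumerate}
\item (Goldman \cite{Goldman}.) The map $(A,B,C,D)\mapsto[A,B][C,D]$ is a submersion at each point of $G^4$ whose entries have no common non-zero fixed vector in $\g$.
\item (Garland \cite{Garland}; see also \cite[Chapter 8]{Kapovich}.) For $\G$ and $\rho_0$ as above, a cocycle $\G\to\mathfrak{so}(3,1)$ whose restriction to each $\Delta_i$ is tangent to a path of parabolic representations is a coboundary.
\item (Richardson \cite{Richardson}.) Let $\mathfrak h\subset\g$ be a semisimple subalgebra. Every subalgebra close to $\mathfrak h$ in the Grassmannian is conjugate to $\mathfrak h$ by an element close to $1$.
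\end{enumerate}
\end{thm}

\subsection{Convex projective manifolds}

A properly convex manifold is a quotient $\Omega/\G$, where $\Omega$ is convex and bounded in an affine chart, and $\G$ acts freely and properly by projective maps. Its volume is the Hausdorff measure of the Hilbert metric.

\begin{defi}[Generalized cusp]
A \emph{generalized cusp} is a properly convex manifold $B\simeq\partial B\times[0,\infty)$ with compact strictly convex boundary and virtually nilpotent fundamental group.
\end{defi}

We state the next two results only in our setting.

\begin{thm}[Thm 0.2 in \cite{CLT}]\label{thm:CLT}
Let $\rho:\G\to\SL(4,\R)$ be close enough to $\rho_0$, and suppose that each $\rho(\Delta_i)$ is triangularizable over $\R$. Then $\rho$ is the holonomy of a properly convex structure on the interior of $M$ whose ends are generalized cusps.
\end{thm}

\begin{thm}[Thms 0.1 and 0.6 in \cite{BCL}]\label{thm:BCL}
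Each such end has a type $k\in\{0,1,2,3\}$. A subgroup of finite index of its holonomy is a lattice in a connected triangular abelian group of dimension $2$ with exactly $k+1$ distinct weights. The end has finite volume if and only if $k\leq1$.

An end of type $0$ is a hyperbolic cusp. For an end of type $3$, the abelian group is diagonal in suitable coordinates, and a closed neighbourhood of the end is the quotient of
$$B_\nu=\{[x_0:x_1:x_2:x_3]\mid \text{all } x_j>0,\ \ x_0\leq x_1^{\nu_1}x_2^{\nu_2}x_3^{\nu_3}\},$$
where $\nu_j>0$ and $\nu_1+\nu_2+\nu_3=1$.
\end{thm}

Following \cite{BDL}, a totally geodesic boundary torus of a properly convex manifold is \emph{principal} if it admits a convex thickening.

\begin{thm}[Thm 1.4 in \cite{BDL}]\label{thm:gluing}
If $M$ has a properly convex structure whose boundary tori are totally geodesic and principal, then the double of $M$ has a properly convex structure.
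\end{thm}

\subsection{Cusps and cubic forms}\label{s:cubic}

Ballas--Cooper--Leitner \cite{BCL2} describe marked generalized cusps by a quadratic form and a cubic form. We need an analytic version of this description, so we give formulas and proofs.

Let $\mathcal C\simeq\R^4$ be the space of symmetric trilinear forms on $\R^2$. For $C\in\mathcal C$, define the symmetric matrix $C_u$ by $\langle C_uv,w\rangle=C(u,v,w)$. Then
$$[C_u,C_v]=-2\kappa\,(uv^T-vu^T),$$
where $\kappa=\kappa(C)$ is the quadratic form of signature $(2,2)$ given by
$$2\kappa=C_{122}(C_{122}-C_{111})+C_{112}(C_{112}-C_{222}).$$
Put
$$Y_C(u)=\begin{pmatrix}0&u^T&0\\ \kappa u&C_u&u\\0&\kappa u^T&0\end{pmatrix},\qquad
N_C=\begin{pmatrix}\kappa&0&1\\0&2\kappa I&0\\ \kappa^2&0&\kappa\end{pmatrix}.$$
Block multiplication gives
\begin{equation}\label{eq:product}
Y_C(u)Y_C(v)=Y_C(C_uv)+\langle u,v\rangle N_C .
\end{equation}
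Indeed, on a vector $w$, the middle block of this identity reads $2\kappa\langle v,w\rangle u+[C_u,C_w]v=2\kappa\langle u,v\rangle w$, and the other blocks are immediate. In particular the $Y_C(u)$ commute.

Let $X_C$ be the traceless part of $Y_C$. Then $\theta X_C=X_{-C}$, so
$$\varphi_{\tau,C}(j,k)=\exp X_C(j+k\tau)$$
is a cusp family. The family \eqref{eq:phi} is obtained from the injective substitution $C=\beta^{\otimes3}$, for which $\kappa=0$.

\begin{lem}\label{lem:cubic}
If $\kappa(C)\geq0$, then $\varphi_{\tau,C}$ is triangularizable over $\R$. If $\kappa(C)>0$, it is diagonalizable with four distinct weights. The set $\{\kappa\geq0\}$ is separating.
\end{lem}

\begin{proof}
If $\kappa=0$, the matrices $C_u$ have a common orthonormal eigenbasis. In this basis $Y_C$ is triangular, with weights of the form $0,\lambda_1u_1,\lambda_2u_2,0$.

If $\kappa>0$, then $Y_C$ kills $(1,0,-\kappa)$. Put $e=(1,0,\kappa)/\sqrt{2\kappa}$. On the complement $\R e\oplus\R^2$, the matrix of $Y_C(u)$ is
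$$\begin{pmatrix}0&\sqrt{2\kappa}\,u^T\\ \sqrt{2\kappa}\,u&C_u\end{pmatrix}.$$
Let $(f_j)$ be a common orthonormal eigenbasis of these symmetric matrices, with weights $\mu_1,\mu_2,\mu_3$, and write $e=\sum\alpha_jf_j$. The vectors $se+Y_C(u)e$ fill $\R e\oplus\R^2$. So the $\alpha_j$ are non-zero and the $\mu_j$ are affinely independent. From $\langle Y_C(u)e,e\rangle=0$ we get $\sum\alpha_j^2\mu_j=0$. Thus the fourth weight $0$ is interior to the triangle of the $\mu_j$.

In both cases, $0$ is the only weight of $Y_C$ which lies in the convex hull of the three others, counted with multiplicity. Hence the weights of $X_C$ determine the scalar $Y_C-X_C$.

Suppose now that $h$ conjugates $\varphi_{\tau,C}$ to $\varphi_{\tau',C'}$. Taking principal logarithms on the two generators, we get $hY_C(u)h^{-1}=Y_{C'}(Au)$, where $A$ is the real linear map with $A1=1$ and $A\tau=\tau'$. By \eqref{eq:product},
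$$Y_{C'}(AC_uv)+\langle u,v\rangle\, hN_Ch^{-1}=Y_{C'}(C'_{Au}Av)+\langle Au,Av\rangle N_{C'}.$$
The upper right entry shows that $A$ is a similarity. It preserves the orientation and fixes $1$, so $A=I$ and $\tau=\tau'$. The middle of the last column then gives $C'_uv-C_uv=\langle u,v\rangle w$ for a fixed vector $w$. The form $\langle u,v\rangle\langle w,\cdot\rangle$ is totally symmetric only if $w=0$. Hence $C=C'$.
\end{proof}

\section{The general case}

Here is the full statement.

\begin{thm}\label{thm:general}
Let $M$ be a compact connected orientable $3$-manifold whose interior is hyperbolic of finite volume, with $t\geq1$ cusps and holonomy $\rho_0$.
\begin{enumerate}
\item Let $G$ be $\SL(4,\R)$ or $\SU(3,1)$. Then $\rho_0$ lies in a real analytic family of dimension at least $t$ of pairwise non-conjugate, discrete and faithful representations in $G$. All of them except $\rho_0$ are Zariski-dense. For $\SL(4,\R)$, they are holonomies of properly convex structures of finite volume. For $\SU(3,1)$, they map the non-trivial peripheral elements to parabolic elements.
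\item At least one of the following holds.
\begin{enumerate}
\item[(i)] The hyperbolic structure is the endpoint of an arc of pairwise inequivalent properly convex structures whose ends are all hyperbolic cusps.
\item[(ii)] Every neighbourhood of $\rho_0$ contains a family of dimension $3t$ of pairwise non-conjugate holonomies of properly convex structures on $M$ with principal totally geodesic boundary. The double of $M$ has a properly convex structure.
\end{enumerate}
\end{enumerate}
\end{thm}

\subsection{A complex hyperbolic version of the count}\label{s:SU}

Let $G=\SU(3,1)$ be the special unitary group of $J$. It is stable under $\theta$, and its Lie algebra is obtained from $\mathfrak{sl}(4,\R)$ by multiplying the odd part by $\ii=\sqrt{-1}$. The $H$-modules $\g^\pm$, the dimensions of $\mathfrak z^\pm$ and the complexification $\SL(4,\C)$ are unchanged. The proof of Proposition \ref{prop:reduction} used nothing else about $G$, so the proposition holds for $\SU(3,1)$.

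We use the cusp family with $P=\R^2$ given by $C=\ii\beta^{\otimes3}$ in the formulas of section \ref{s:cubic}. The identity \eqref{eq:product} is polynomial in $C$, so it still holds. The weight $0$ is the only multiple weight of $Y_C$. For small $\beta$, the principal logarithms of the generators are $X_C(1)$ and $X_C(\tau)$. So the last paragraph of the proof of Lemma \ref{lem:cubic} applies, and $P$ is separating.

The next lemma takes the place of Theorem \ref{thm:CLT}. Stability results of this kind, under a uniformity condition on the cusps, are found in \cite{Bowditch,Weisman}. We give a direct proof.

\begin{lem}\label{lem:discrete}
For this family and $z$ small, $\rho_z$ is discrete and faithful. It maps the non-trivial peripheral elements to parabolic elements.
\end{lem}

\begin{proof}
Let $\mathbb B$ be the ball model of complex hyperbolic $3$-space, with curvature in $[-4,-1]$. It contains $\mathbf H^3_\R$ as a totally geodesic subspace, on which $\G$ acts through $\rho_0$. Let $\mathcal K\subset\mathbf H^3_\R$ be the complement of an invariant family of disjoint open horoballs, one at each parabolic point. We may assume that the origin $o$ lies in $\mathcal K$. Choose $D$ such that every point of $\mathcal K$ is within $D$ of $\G o$.

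\smallskip
\noindent{\bf The cusps.} Take orthonormal coordinates in which $\beta=(|\beta|,0)$, and suppose $\lambda=|\beta|^3\leq1$. The upper right entry of $\exp Y_C(u)$ is
$$\frac{u_2^2}{2}+\frac{1+\ii\lambda u_1-e^{\ii\lambda u_1}}{\lambda^2},$$
where the second term is $u_1^2/2$ if $\lambda=0$. That term has non-negative real part. Its modulus is at least $c\min(u_1^2,|u_1|)$, because $|1+\ii s-e^{\ii s}|\geq c\min(s^2,|s|)$ for some absolute $c>0$. As $\exp X_C(u)$ and $\exp Y_C(u)$ differ by a scalar of modulus one, $\exp X_C(u)$ tends to infinity with $u$, uniformly in $\beta$. It also multiplies the first basis vector by a number of modulus one, so it preserves the horospheres centred at $\infty=[1:0:0:0]$. In particular it is parabolic for $u\neq0$.

Let $S\subset\G$ be finite and put $\mathcal S=\bigcup_iS\Delta_iS$. We claim that, as $z\to0$,
\begin{equation}\label{eq:uniform}
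\rho_z(\sigma)o\to\rho_0(\sigma)o\quad\text{in }\overline{\mathbb B},\text{ uniformly in }\sigma\in\mathcal S.
\end{equation}
Pointwise convergence is clear. So it suffices to consider $z_k\to0$ and $\sigma_k=s\alpha_ks'$, with $s,s'$ fixed and $\alpha_k$ tending to infinity in one $\Delta_i$. By the previous paragraph, the points $g_i(z_k)^{-1}\rho_{z_k}(\alpha_ks')o$ leave every compact subset of $\mathbb B$ and stay between two horospheres centred at $\infty$. So they converge to $\infty$, and $\rho_{z_k}(\sigma_k)o\to\rho_0(s)g_i^0\infty$. The points $\rho_0(\sigma_k)o$ have the same limit. This proves \eqref{eq:uniform}.

\smallskip
\noindent{\bf Chains.} Write $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$. Let $\delta$ be a hyperbolicity constant of $\mathbb B$, so that $(x|y)_w\geq\min((x|v)_w,(v|y)_w)-\delta$. Put $R=3D+1$ and $L=2D+2R+2\delta+2$.

Let $\gamma\in\G$ satisfy $d(o,\gamma o)\geq L$. Choose points $y_0=o,y_1,\dots,y_r=\gamma o$ of $\mathcal K$, in this order on $[o,\gamma o]$, with $d(y_j,y_{j+1})\geq L$ and $r$ maximal. Choose $h_j\in\G$ with $d(h_jo,y_j)\leq D$, $h_0=1$ and $h_r=\gamma$. The elements $\sigma_j=h_j^{-1}h_{j+1}$ satisfy
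\begin{equation}\label{eq:chain}
d(o,\sigma_jo)\geq L-2D,\qquad(\sigma_{j-1}^{-1}o\,|\,\sigma_jo)_o\leq3D.
\end{equation}
If $d(y_j,y_{j+1})<2L$, then $\sigma_j$ lies in a fixed finite set. Otherwise, by maximality, the part of $[y_j,y_{j+1}]$ at distance at least $L$ from both ends lies in a single horoball. Then $h_jo$ and $h_{j+1}o$ are within $L+D$ of its horosphere. Each $\Delta_i$ acts cocompactly on its own horosphere. Hence there is a finite symmetric set $S\ni1$, independent of $\gamma$, such that every $\sigma_j^{\pm1}$ lies in $\mathcal S$.

\smallskip
\noindent{\bf Perturbation.} In the ball model,
$$e^{-2(x|y)_o}=\frac{|1-x\cdot\bar y|+\sqrt{|1-x\cdot\bar y|^2-(1-|x|^2)(1-|y|^2)}}{(1+|x|)(1+|y|)}.$$
This function is uniformly continuous on $\overline{\mathbb B}\times\overline{\mathbb B}$, and $(x|x)_o=d(o,x)$. By \eqref{eq:uniform} and \eqref{eq:chain}, for $z$ small independently of $\gamma$, the points $o_j=\rho_z(h_j)o$ satisfy
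$$d(o_j,o_{j+1})\geq2R+2\delta+1,\qquad(o_{j-1}|o_{j+1})_{o_j}\leq R.$$
By induction, $(o_0|o_{j+1})_{o_j}\leq R+\delta$. Indeed, this bound at step $j-1$ gives $(o_0|o_{j-1})_{o_j}>R+\delta$, and hyperbolicity then gives the bound at step $j$. So $d(o_0,o_{j+1})\geq d(o_0,o_j)+1$, and $d(o,\rho_z(\gamma)o)\geq1$.

Only finitely many $\gamma\neq1$ satisfy $d(o,\gamma o)<L$, and for small $z$ their images do not fix $o$. Therefore $\rho_z$ is discrete and faithful.
\end{proof}

\subsection{When no deformation keeps the cusps hyperbolic}\label{s:open}

We return to $G=\SL(4,\R)$ and apply Proposition \ref{prop:reduction} to the whole family $\varphi_{\tau,C}$. This gives an odd map $F(y,C_1,\dots,C_t)$ with values in $\R^{n+t}$.

\begin{prop}\label{prop:open}
Suppose that $y=0$ is an isolated zero of $F(y,0)$. Then every neighbourhood of $0$ in $F^{-1}(0)$ contains a submanifold of dimension $3t$ on which $\kappa(C_i)>0$ for all $i$.
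\end{prop}

\begin{proof}
Choose real linear coordinates $(h,h')\in\C^2$ on $\mathcal C$ in which $\kappa=|h|^2-|h'|^2$. For $s$ in the open unit polydisc of $\C^t$ and $h\in\C^t$, let $C(s,h)\in\mathcal C^t$ have components $(h_i,s_ih_i)$. Take $\varepsilon>0$ as small as we wish, with $F(y,0)\neq0$ for $|y|=\varepsilon$. Then take $r_0>0$ small, so that $F(y,C(s,h))\neq0$ for all $s$ whenever $|y|=\varepsilon$ and $|h|\leq r_0$. Put
$$A=\{(s,h)\mid 0<|h|<r_0,\ F(y,C(s,h))=0\text{ for some }|y|\leq\varepsilon\}.$$
Fix $s$ and $0<r<r_0$. Apply Proposition \ref{prop:BU} to $F(y,C(s,h))$ on $K=\{|y|\leq\varepsilon,\ |h|\leq r\}$, with $\pi(y,h)=h$. All the zeros on $\partial K$ have $|h|=r$. So the fibre of $A$ over $(s,r)$ has dimension at least $t-1$, and $\dim A\geq3t$.

Partition $A$ according to the set $I=\{i\mid h_i\neq0\}$, and choose a piece of dimension at least $3t$. On this piece, the map $(s,h)\mapsto C(s,h)$ forgets only the $s_i$ with $i\notin I$. So its image has dimension at least $t+2|I|$. By subanalytic choice and stratification, there is a submanifold $\mathcal W\subset F^{-1}(0)$ of dimension $t+2|I|$ with the following properties: $\kappa(C_i)>0$ for $i\in I$, $C_i=0$ for $i\notin I$, and $z\mapsto(C_i)_{i\in I}$ is injective on $\mathcal W$. It remains to prove that $|I|=t$.

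Let $\mathfrak a$ be the space of traceless diagonal matrices. We use Lemma \ref{lem:cubic} and shrink $\mathcal W$. Then, for $i\in I$, a matrix depending smoothly on $z\in\mathcal W$ conjugates $\rho_z|_{\Delta_i}$ to $\exp\Lambda_i(z)$, with $\Lambda_i(z)\in\Hom(\Delta_i,\mathfrak a)$. By the same lemma, $\Lambda=(\Lambda_i)_{i\in I}$ is injective. So it is an immersion at some point $z$.

Two tangent vectors $v,w$ at $z$ define classes in $H^1(M,\g)$, with coefficients twisted by $\rho_z$. The class $\tr(v\cup w)\in H^2(M,\R)$ vanishes on $\sum_i[T_i]$, which is a boundary. For $i\notin I$, the restrictions of $v$ and $w$ to $T_i$ are represented by homomorphisms into the same conjugate of $X_0(\R^2)$. The trace form vanishes there, so $T_i$ contributes $0$. For $i\in I$, they are represented by $v_i=d\Lambda_i(v)$ and $w_i=d\Lambda_i(w)$, and $T_i$ contributes
$$\pm\,\tr\big(v_i(a_i)w_i(b_i)-v_i(b_i)w_i(a_i)\big).$$
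This is a symplectic form on the $6$-dimensional space $\Hom(\Delta_i,\mathfrak a)$. So the image of $d\Lambda$ is isotropic in a symplectic space of dimension $6|I|$. Hence $t+2|I|\leq3|I|$, that is, $|I|=t$.
\end{proof}

\begin{rem}
The hypothesis of \cite{BDL} is that $H^1(\G,\g)\to\bigoplus_iH^1(\Delta_i,\g)$ is injective. The argument of Lemma \ref{lem:even} then shows that $\partial F/\partial y$ is injective at $0$. So Proposition \ref{prop:open} covers their case.
\end{rem}

The passage from diagonal cusps to a totally geodesic boundary is due to \cite{BDL}. We include the argument, since their statement carries the rigidity hypothesis.

\begin{lem}\label{lem:principal}
A properly convex structure on the interior of $M$ whose ends all have type $3$ extends to a properly convex structure on $M$ with principal totally geodesic boundary.
\end{lem}

\begin{proof}
Let $\Omega$ be the developing image. Fix an end, and use the coordinates of Theorem \ref{thm:BCL}, so that $B_\nu$ is a closed subset of $\Omega$. Let $\Theta$ be the open triangle $\{x_0=0,\ x_1,x_2,x_3>0\}$. It lies in $\overline{B_\nu}\setminus B_\nu$, hence in $\partial\Omega$.

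The weight of $x_0$ is interior to the triangle of the three other weights. So, for $j=1,2,3$, some peripheral element has a simple largest eigenvalue on the $j$-th axis. If $x_j$ took both signs on the cone over $\Omega$, iterating this element would put the whole axis in the closure of the cone. This contradicts proper convexity. Thus $x_1,x_2,x_3>0$ on $\Omega$. As $\Omega$ misses $\Theta$, we also have $x_0>0$.

By convexity, $\Omega=\{0<x_0<f(x_1,x_2,x_3)\}$ for a concave homogeneous function $f$ on the positive octant. The function $f$ is finite, since otherwise $\Omega$ would be a simplex and $\G$ would be virtually abelian. Adding to $\Omega$ the translates of $\Theta$, for all the ends, gives a convex set whose quotient is $M$, with totally geodesic boundary. Finally, for any $\varepsilon>0$, the set $\{-\varepsilon f<x_0<f\}$ is properly convex and invariant under the peripheral group. It is a convex thickening across $\Theta$.
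\end{proof}

\subsection{Conclusion}

We now prove Theorem \ref{thm:general}. For $\SL(4,\R)$, part (1) is Theorem \ref{thm:finite}. For $\SU(3,1)$, the family of section \ref{s:SU} gives an odd map from a neighbourhood of $0$ in $\R^{n+2t}$ to $\R^{n+t}$. By Proposition \ref{prop:BU}, its zero set has dimension at least $t$ at $0$. Proposition \ref{prop:reduction}(b) and Lemma \ref{lem:discrete} give the other assertions.

For part (2), consider the map $F$ of section \ref{s:open}. By Lemma \ref{lem:cubic}, Proposition \ref{prop:reduction}(b) and Theorem \ref{thm:CLT}, its small zeros with all $\kappa(C_i)\geq0$ give pairwise non-conjugate holonomies of properly convex structures with generalized cusps. As in the proof of Theorem \ref{thm:finite}, these structures are pairwise inequivalent.

If $0$ is not an isolated zero of $F(y,0)$, the curve selection lemma gives an arc of zeros along which all $C_i$ vanish. The ends then have type $0$, and (i) holds. Otherwise, Proposition \ref{prop:open} gives families of dimension $3t$ in which every peripheral group has four distinct weights, so that all the ends have type $3$. Lemma \ref{lem:principal} and Theorem \ref{thm:gluing} then give (ii). \qed

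\end{document}
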